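\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Surv}{\mathsf{Surv}}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp Fourier decay for self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
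Let $\mu$ be a non-atomic self-similar measure on $\R$ whose contraction ratios are algebraic and generate a multiplicative group of rank $d\geq2$. We prove that $\widehat\mu(\xi)=O((\log|\xi|)^{-(d-1)/2})$, for arbitrary translations and weights. The exponent is optimal for every $d$. For instance, every self-similar measure for $\{x/2,\ x/3+2/3\}$ decays at the exact rate $(\log|\xi|)^{-1/2}$. We also give an arithmetic condition under which the decay beats every power of the logarithm. For real contraction ratios we obtain logarithmic decay under an exponentially weaker diophantine condition than that of Li and Sahlsten. The main tool is a uniform bound on the escape probabilities of a killed random walk on $\Z^d$.
\end{abstract}

\maketitle

\section{Introduction and the main results}

A trigonometric series can converge to zero outside a null set $F$ without being trivial. The classical way to show that a closed set $F$ has this property, that is, $F$ is a \textit{set of multiplicity}, is to find a probability measure $\mu$ on $F$ whose Fourier transform
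$$\widehat\mu(\xi):=\int e(-\xi x)\,d\mu(x),\qquad e(x):=e^{2\pi ix},$$
vanishes at infinity. Such measures are called \textit{Rajchman}. Erd\H{o}s \cite{Erdos} and Salem \cite{Salem} found that for Bernoulli convolutions this property is governed by Pisot numbers. Applications to normal numbers and Diophantine approximation require in addition a rate of decay, and the rate is the subject of this article.

Let $f_j(x)=r_jx+b_j$, $j\in\cA$, be finitely many similitudes with $0<r_j<1$, and let $p_j>0$ be weights with sum $1$. The associated \textit{self-similar measure} is the probability measure satisfying $\mu=\sum_jp_jf_j\mu$. We always assume that its support $F$ is not a singleton, and we impose no separation condition. Let $\Gamma\subset\R_{>0}$ be the multiplicative group generated by the $r_j$. It is isomorphic to $\Z^d$ for some $d\geq1$, and $d\geq2$ precisely when some $\log r_i/\log r_j$ is irrational.

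Li and Sahlsten \cite{LS} proved by renewal theory that $\mu$ is Rajchman when $d\geq2$. If moreover some $\log r_i/\log r_j$ is diophantine, meaning irrational and not Liouville, they obtained
\begin{equation}\label{eq:LS}
|\widehat\mu(\xi)|=O\big((\log|\xi|)^{-\beta}\big)
\end{equation}
for some $\beta>0$. The case $d=1$ was then treated by Br\'emont \cite{Bremont} and Varj\'u and Yu \cite{VY}, and \eqref{eq:LS} was extended to other settings in \cite{AHW,BKS}. Lee \cite{Lee} made $\beta$ explicit, with a value that never exceeds $1/54$. Solomyak \cite{Solomyak} proved power decay for all contraction ratios outside an unspecified set of Hausdorff dimension zero. In the other direction, Baker and Banaji \cite{BB} constructed Rajchman examples with $d=1$ and arbitrarily slow decay. They also report work in progress by Paukkonen, Sahlsten and Streck, which gives measures satisfying the hypothesis of \cite{LS} whose decay is only logarithmic along a subsequence.

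Our main result gives the best exponent in \eqref{eq:LS} for algebraic contraction ratios. It depends on nothing but the rank.

\begin{theorem}\label{thm:main}
Suppose that the $r_j$ are algebraic and $d\geq2$. Then, for all translations and weights,
$$|\widehat\mu(\xi)|=O\big((\log|\xi|)^{-(d-1)/2}\big),\qquad|\xi|\to\infty.$$
\end{theorem}

Whether this rate is attained depends on an averaged form of the Pisot condition. Let $K=\Q(r_j:j\in\cA)$, and let $v_0$ be the place given by the inclusion $K\subset\R$. Let $S$ consist of the archimedean places of $K$ and the finite places at which some $r_j$ is not a unit, and put $S':=S\setminus\{v_0\}$. With the absolute values normalised so that the product formula holds, define
$$\chi_v:=\sum_{j\in\cA}p_j\log|r_j|_v,\qquad v\in S.$$
These numbers add up to zero and $\chi_{v_0}<0$, so $\chi_v>0$ for at least one $v\in S'$.

\begin{theorem}\label{thm:sharp}
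Suppose that the $r_j$ are algebraic and $d\geq2$.
\begin{enumerate}[\upshape(i)]
\item Assume that $\chi_v>0$ for all $v\in S'$ and $b_j\in K$ for all $j$. Assume also that for some $s<1$ there are arbitrarily short intervals $I$ with $\mu(I)\geq|I|^s$. Then
$$\sup_{|\xi|\geq T}|\widehat\mu(\xi)|\asymp(\log T)^{-(d-1)/2},\qquad T\to\infty.$$
\item If $\chi_v<0$ for some $v\in S'$, then for some $c>0$,
$$|\widehat\mu(\xi)|=O\big(\exp(-c(\log\log|\xi|)^2)\big),\qquad|\xi|\to\infty.$$
\end{enumerate}
\end{theorem}

The condition on intervals in (i) holds as soon as $p_j>r_j$ for some $j$, as one sees from the images of $F$ under the iterates of $f_j$. Some such condition is needed, since Lebesgue measure on $[0,1]$ is self-similar with ratios $1/2,1/3,1/6$. Taking the $r_j$ to be the reciprocals of $d$ primes shows that Theorem \ref{thm:main} is optimal for every $d$.

For the system $\{x/2,\ x/3+2/3\}$, part (i) applies to all weights, so the exact rate is $(\log|\xi|)^{-1/2}$. For $\{x/2,\ 2x/3+1/3\}$ with weights $(p,1-p)$ we have $\chi_2=(2p-1)\log2$ and $\chi_3>0$. The exact rate is therefore $(\log|\xi|)^{-1/2}$ when $p>1/2$, while for $p<1/2$ the decay is faster than every power of $\log|\xi|$.

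\begin{remark}
The counting theorem of Pollington, Velani, Zafeiropoulos and Zorin \cite[Theorem 1]{PVZZ} requires $\beta>2$ in \eqref{eq:LS}, and reaching this threshold was the stated motivation of \cite{Lee}. Theorem \ref{thm:main} reaches it when $d\geq6$, and Theorem \ref{thm:sharp}(ii) reaches it in every rank $d\geq2$.
\end{remark}

What happens for real contraction ratios? Theorem \ref{thm:main} is then false, even under the hypothesis of \cite{LS}, and no rank guarantees an exponent above $1/2$.

\begin{theorem}\label{thm:baire}
Let $d\geq3$ and let $\omega(\xi)\to\infty$ as $\xi\to\infty$. There is a self-similar measure of rank $d$, with $1/2$ and $1/3$ among its contraction ratios, such that
$$\limsup_{\xi\to\infty}\ \omega(\xi)(\log\xi)^{1/2}|\widehat\mu(\xi)|=\infty.$$
\end{theorem}

On the other hand, \eqref{eq:LS} persists far into the Liouville range. Recall from \cite[Proposition 2.2]{FL} that there is $\alpha\in(0,1]$ with $\mu(I)=O(|I|^\alpha)$ for all intervals $I$.

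\begin{theorem}\label{thm:real}
Let the $r_j$ be real. Suppose that for some $i,j$ and some $c>0$, $l\geq1$,
$$\Big|q\,\frac{\log r_i}{\log r_j}-m\Big|\geq c\exp(-q^l)\qquad\text{for all integers $m$ and $q\geq1$}.$$
Then \eqref{eq:LS} holds with $\beta=\alpha\min\{1/10,\,1/(4l)\}$.
\end{theorem}

Every diophantine number satisfies this condition with $l=1$. So under the hypothesis of \cite{LS} one can take $\beta=\alpha/10$, whatever the diophantine exponent.

It is natural to ask whether $\beta=1/2$ works for all real ratios with $d\geq2$. We do not prove this, nor do we remove the diophantine condition from Theorem \ref{thm:real} altogether. We also leave open the exact rate in the algebraic cases not covered by Theorem \ref{thm:sharp}(i).

Let us describe the method and its sources. Following Varj\'u and Yu \cite{VY}, we bound $|\widehat\mu(\xi)|$ by the survival probability of a random walk on $\Gamma$, which risks being killed at $\gamma$ unless a fixed multiple of $\xi\gamma$ is nearly an integer. A Pisot-type argument, in the spirit of \cite{Kershner,BS}, divides $\Gamma$ into regions labelled by elements of $K$, and the walk pays a constant factor whenever it changes region. The picture of a walk crossing arithmetically separated regions, and gaining from the randomness of its exit points, comes from Tao's work on the Collatz map \cite{Tao}. The new ingredient is Proposition \ref{prop:flux}: the probabilities of leaving a region for good and surviving have a bounded sum over \textit{all} its sites. A surviving walk must therefore pass through what amounts to boundedly many gates. The chance of hitting a given site at distance $\log|\xi|$ is $O((\log|\xi|)^{-(d-1)/2})$, which explains the exponent. Our lower bound uses frequencies chosen as by Erd\H{o}s \cite{Erdos} and a lift to a compact group as in \cite{Bremont}. The category argument for Theorem \ref{thm:baire} is modelled on \cite{BB}.

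\medskip
\textbf{Organisation of the paper.} Section \ref{sec:walk} introduces the killed walk and states the escape estimates. Section \ref{sec:decay} deduces the four theorems from them, and Section \ref{sec:escape} proves the estimates. We write $A\ll B$ for $A\leq CB$. The constants $c,C>0$ may change from line to line. They depend on the iterated function system and the weights, but never on the frequency, the starting point of the walk or a label.

\section{Escape estimates for killed random walks}\label{sec:walk}

\subsection{The random walk}
Since $F$ is not a singleton, some $f_i$ and $f_j$ have different fixed points. Then $f_i\circ f_j$ and $f_j\circ f_i$ are distinct maps with the same ratio. Now $\mu$ is also generated by the maps $f_j$ with weights $p_j/2$ together with the maps $f_i\circ f_j$ with weights $p_ip_j/2$. Passing to this system preserves $\Gamma$, $K$ and $S$, and multiplies each $\chi_v$ by $3/2$. So we may assume throughout that
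$$r_1=r_2,\qquad b_1\neq b_2,\qquad\text{the quotients $r_i/r_j$ generate }\Gamma.$$

When the $r_j$ are algebraic, $\gamma\mapsto(\log|\gamma|_v)_{v\in S}$ embeds $\Gamma$ as a discrete subgroup of $\R^S$, and we put $\|\gamma\|:=\max_{v\in S}|\log|\gamma|_v|$. Otherwise $\|\cdot\|$ is any norm on $\Gamma\cong\Z^d$. Elements of $\Gamma$ are called \textit{sites}, and the distance between two sites is $\|\gamma'/\gamma\|$. Put $\sigma:=\max\{1,\|r_j\|:j\in\cA\}$.

Let $w_1,w_2,\dots$ be independent letters with law $(p_j)$. Under $\P_\gamma$ set $Z_n:=\gamma r_{w_1}\cdots r_{w_n}$, and write $\P=\P_1$. The walk visits each site at most once. Let $G(\gamma):=\sum_n\P(Z_n=\gamma)$. We use three standard facts:
\begin{gather}
G(\gamma)\ll(1+\|\gamma\|)^{-(d-1)/2},\qquad\sum_{n\geq t}\P_\gamma(Z_n=\gamma')\ll t^{-(d-1)/2}\quad(t\geq1);\label{eq:green}\\
G(\gamma_N)\gg N^{-(d-1)/2}\quad\text{if $\gamma_N$ is within $O(1)$ of the mean of $Z_N$ and $N$ is large};\label{eq:greenlow}\\
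\text{the laws of $Z_t$ and $Z_t\gamma$ differ by $O(\|\gamma\|/\sqrt t)$ in total variation}.\label{eq:tv}
\end{gather}
Indeed, in additive notation the differences of the steps generate $\Z^d$, so the local limit theorem \cite[\S22]{BR} applies, with a non-zero mean step $\mathbf m$. Summing it over $|n-N|\leq\sqrt N$ gives \eqref{eq:greenlow}. Splitting the walk into two halves and using Hoeffding's inequality gives $\P(Z_n=x)\ll n^{-d/2}\exp(-c\|x-n\mathbf m\|^2/n)$. Summing this over $n$ and using $\|Z_n\|\asymp n$ gives \eqref{eq:green}. For \eqref{eq:tv} it is enough to take $\gamma=r_i/r_j$. If we condition on all the letters other than $i$ and $j$, it becomes the same statement for a binomial distribution.

\subsection{Killing}
Fix a frequency $\xi$. For a ratio $r$ of the system put
$$\pi(r):=\sum_{j:\,r_j=r}p_j,\qquad W(\gamma,r):=\Big|\sum_{j:\,r_j=r}p_je(-\xi\gamma b_j)\Big|.$$
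When the walk steps from $\gamma$ to $\gamma r$, we \textit{kill} it with probability $1-W(\gamma,r)/\pi(r)$, using independent randomness. The trajectory $(Z_n)$ remains defined after the killing. The walk is \textit{alive at time $n$} if it was not killed in its first $n$ steps, and $\Surv$ is the event that it is never killed. Since $r_1=r_2$,
\begin{equation}\label{eq:kill}
\P_\gamma(\text{killed in the first step})\gg\dist((b_1-b_2)\xi\gamma,\Z)^2.
\end{equation}

\subsection{Labels and depth}
In the rest of this section the $r_j$ are algebraic and $d\geq2$. Let $\fo:=\Z[\Gamma]\subset K$. Its integral closure is the ring $\mathcal O_S$ of $S$-integers, in which it has finite index. Hence $\fo$ is a cocompact lattice in $K_S:=\prod_{v\in S}K_v$.

Let $\psi$ be the standard additive character of $K_S$ (see \cite{Tate}), with the sign chosen so that $\psi(\iota(x))=e(x)$. Here $\iota:\R\to K_S$ is the inclusion of the factor $K_{v_0}$. The annihilator
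$$\Lambda:=\{a\in K_S:\psi(a\fo)=1\}$$
is an $\fo$-submodule of $K$ commensurable with $\mathcal O_S$, and $K_S/\Lambda$ is the Pontryagin dual of $\fo$. The product formula gives $\prod_{v\in S}|a|_v\gg1$ for $0\neq a\in\Lambda$. Consequently, for such $a$ and $H\geq1$,
\begin{equation}\label{eq:liouville}
\log|a|_v\leq H\ \text{ for all }v\in S\quad\Longrightarrow\quad\log|a|_v\geq-CH\ \text{ for all }v\in S.
\end{equation}

Fix a relatively compact set $\Omega\subset K_S$ of representatives for $K_S/\Lambda$ which contains a neighbourhood of $0$. Choose a neighbourhood $U$ of $0$ with $U\subset\Omega$ and $r_jU\subset\Omega$ for all $j$. The class of $\iota(x)$ is the character $a\mapsto e(xa)$ of $\fo$, and $\Gamma$ spans $\fo$ additively. So there are a finite set $B\subset\Gamma$ and $\delta>0$ such that
\begin{equation}\label{eq:dual}
\dist(x\beta,\Z)\leq\delta\ \text{ for all }\beta\in B\quad\Longrightarrow\quad\iota(x)\in\Lambda+U.
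\end{equation}
Choose $\gamma_0\in\Gamma$ such that $\gamma_0B$ lies in the semigroup generated by the $r_j$, and put
$$y:=(b_1-b_2)\gamma_0\,\xi.$$
The \textit{label} of a site $\gamma$ is the unique $\theta(\gamma)\in\Lambda$ with
$$\iota(y\gamma)-\theta(\gamma)\gamma\in\Omega.$$
A \textit{change} occurs at time $n$ if $\theta(Z_n)\neq\theta(Z_{n-1})$. A \textit{run} is a time interval on which $\theta(Z_n)$ is constant.

\begin{lemma}\label{lem:labels}
\begin{enumerate}[\upshape(a)]
\item We have $|\theta(\gamma)\gamma|_v\ll1$ for $v\in S'$ and $|\theta(\gamma)\gamma-y\gamma|\ll1$. Moreover, $\theta(\gamma)=0$ if $|y\gamma|\leq c$, and $\theta(\gamma)\neq0$ if $|y\gamma|\geq C$.
\item If $\theta(\gamma)\neq\theta(\gamma')$, then $\big|\log|(\theta(\gamma)-\theta(\gamma'))\gamma|_v\big|\ll1+\|\gamma'/\gamma\|$ for all $v\in S$.
\item The probability that the walk makes $k$ changes and is alive at the $k$th is $O(e^{-ck})$.
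\end{enumerate}
\end{lemma}

Fix any place $v\in S'$ with $\chi:=\chi_v>0$. The \textit{depth} of a site is
$$D(\gamma)=D_v(\gamma):=-\log|\theta(\gamma)\gamma|_v\in[-C,\infty].$$
The definition gives the first of the following implications, and Lemma \ref{lem:labels}(b) gives the second:
\begin{align}
\theta(\gamma)=\theta(\gamma')&\quad\Longrightarrow\quad D(\gamma)=D(\gamma')+\log|\gamma'/\gamma|_v,\label{eq:same}\\
\theta(\gamma)\neq\theta(\gamma')&\quad\Longrightarrow\quad\min\{D(\gamma),D(\gamma')\}\leq C_0(1+\|\gamma'/\gamma\|).\label{eq:different}
\end{align}
Thus a long run typically starts at a deep site, and nearby deep sites have the same label.

\subsection{The estimates}
Put $M:=\lceil3+12/\chi\rceil$. For an integer $L\geq1$ define the stopping time
$$T_L:=\min\{n\geq1:D(Z_n)\geq L\text{ or }n=ML\}.$$
For $0<\eps\leq1$, let $\cL(L,\eps)$ be the event that there is a time $n\in[\eps L,ML]$ such that
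\begin{itemize}
\item the walk is alive at time $n$,
\item $D(Z_j)<L$ for $1\leq j<n$, and
\item either $D(Z_n)\geq L$ or $n\geq ML/2$.
\end{itemize}
In particular, $\cL(L,\eps)$ occurs if $T_L\geq\eps L$ and the walk is alive at time $T_L$.

\begin{prop}\label{prop:late}
We have $\P_\gamma(\cL(L,\eps))\ll_\eps\exp(-c\sqrt{\log L})$.
\end{prop}

Next define the \textit{escape probabilities}
\begin{align*}
h_L(\gamma)&:=\P_\gamma\big(\text{alive at time $T_L$, and }\theta(Z_n)\neq\theta(\gamma)\text{ for }1\leq n\leq T_L\big),\\
h_\infty(\gamma)&:=\P_\gamma\big(\Surv,\text{ and }\theta(Z_n)\neq\theta(\gamma)\text{ for all }n\geq1\big).
\end{align*}
They are non-increasing in $L$, and $h_\infty\leq h_L$.

\begin{prop}\label{prop:flux}
For every label $\theta$, every $L$ and every ball $\mathcal B$ of radius $L$,
$$\sum_{\gamma\in\mathcal B,\ \theta(\gamma)=\theta}h_L(\gamma)\ll1.$$
Consequently $\sum_{\theta(\gamma)=\theta}h_\infty(\gamma)\ll1$.
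\end{prop}

\begin{prop}\label{prop:deep}
If $D(\gamma)\geq\rho\geq1$, then $h_\infty(\gamma)\ll_A\rho^{-A}$ for every $A>0$.
\end{prop}

\section{Proof of the Fourier decay}\label{sec:decay}

\subsection{Reduction to the killed walk}
Under $\P$, the random variable $X:=\sum_{n\geq0}b_{w_{n+1}}Z_n$ has law $\mu$.

\begin{lemma}\label{lem:reduction}
If the event $\cN$ is determined by the trajectory $(Z_n)$, then
$$|\E[e(-\xi X)\one_\cN]|\leq\P(\cN\cap\Surv).$$
In particular, $|\widehat\mu(\xi)|\leq\P(\Surv)$.
\end{lemma}

\begin{proof}
Given the trajectory, the letters are independent. Hence the conditional expectation of $e(-\xi X)$ has modulus $\prod_nW(Z_n,Z_{n+1}/Z_n)/\pi(Z_{n+1}/Z_n)$. This is the conditional probability of $\Surv$.
\end{proof}

By Lemma \ref{lem:labels}(a), the label of $Z_n$ is eventually $0$. So a label $\theta\neq0$ that is visited at all has a last visit. Summing over the time and place of this visit, and using \eqref{eq:green}, we obtain for any $E\subset\Gamma$ and $t\geq1$
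\begin{equation}\label{eq:lastexit}
\P(\Surv,\text{ the last visit to $\theta$ is in $E$ at a time}\geq t)\ll t^{-(d-1)/2}\sum_{\gamma\in E,\ \theta(\gamma)=\theta}h_\infty(\gamma).
\end{equation}

Let $\Psi(N)$ be the supremum of $\P(\Surv)$ over all $\xi$ with $|y|\geq e^N$. Starting the walk at $\gamma$ has the same effect on survival as replacing $\xi$ by $\xi\gamma$. Therefore $\P_\gamma(\Surv)\leq\Psi(N)$ whenever $|y\gamma|\geq e^N$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $|y|\geq e^N$ with $N$ large, and put $L:=\lfloor N/(2\sigma(M+1))\rfloor$. For $n\leq(M+1)L$ we have $\|Z_n\|\leq N/2$. Hence $|yZ_n|\geq e^{N/2}$ and $\theta(Z_n)\neq0$.

The ball $\|\gamma\|\leq N/2$ is covered by $O(1)$ balls of radius $cL$. By \eqref{eq:different}, its sites of depth at least $L$ therefore carry only $O(1)$ labels. Applying \eqref{eq:lastexit} and Proposition \ref{prop:flux} to each of these labels gives
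$$\P\big(\Surv,\ D(Z_n)\geq L\text{ for some }L<n\leq(M+1)L\big)\ll N^{-(d-1)/2}.$$
On every other surviving path, the walk restarted at time $L$ realises $\cL(L,1)$, and it then survives from $Z_{(M+1)L}$. Proposition \ref{prop:late} and the Markov property yield
$$\Psi(N)\leq CN^{-(d-1)/2}+C\exp(-c\sqrt{\log N})\,\Psi(N/2).$$
So $V(N):=N^{(d-1)/2}\Psi(N)$ satisfies $V(N)\leq C+\frac12V(N/2)$ for large $N$, and $V$ is bounded. Lemma \ref{lem:reduction} completes the proof.
\end{proof}

\subsection{Decay faster than every power of the logarithm}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Let $u\in S'$ satisfy $\chi_u<0$. Depth still refers to a place $v$ with $\chi_v>0$. Let $|y|=e^N$, fix a small $\eps>0$, and put
$$n_1:=\Big\lfloor\frac{(1-2\eps)N}{|\chi_{v_0}|}\Big\rfloor,\qquad n_2:=\Big\lfloor\frac{(1-\eps)N}{|\chi_{v_0}|}\Big\rfloor,\qquad t:=\lfloor N^{1-1/(10d)}\rfloor.$$
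Let $\mathcal G$ be the event that the walk is alive at time $n_2$, has made fewer than $\log^3N$ changes by then, and has all its increments $Z_j/Z_i$, $i<j\leq n_2$, within $N^{2/3}$ of their means. By Lemma \ref{lem:labels}(c) and Hoeffding's inequality, $\P(\Surv\setminus\mathcal G)\ll\exp(-c\log^3N)$.

On $\mathcal G$ we have $|yZ_j|\geq e^{\eps N/2}$ for $j\leq n_2$. Each of the intervals $[0,n_1/2]$ and $[n_1,n_2]$ contains a run of length $\gg_\eps N/\log^3N$. We may take the first run to start at a time $m$ which is $0$ or the time of a change. Let $\theta\neq0$ be its label. The second run starts at a time $n$ with $D(Z_n)\geq t$, by \eqref{eq:same}.

We claim that $\theta(Z_n)\neq\theta$. Otherwise Lemma \ref{lem:labels}(a) at time $n$ bounds $\theta Z_n$ by $e^{3\eps N}$ at every place of $S$. The same lemma at time $m$ gives
$$\log|\theta Z_n|_u\leq C+\chi_un_1/2+N^{2/3}\leq-cN,$$
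with $c$ independent of $\eps$. For small $\eps$ this contradicts \eqref{eq:liouville}.

Let $\tau$ be the last time before $n$ with label $\theta$. Then $\tau\geq m+t$ and $\|Z_\tau\|\ll N$, and the walk restarted at $\tau$ realises the event that defines $h_t(Z_\tau)$. The time $m$ is one of $O(\log^3N)$ stopping times, and a ball of radius $O(N)$ is covered by $O((N/t)^d)$ balls of radius $t$. Summing over $\tau$ and $Z_\tau$ with the help of \eqref{eq:green} and Proposition \ref{prop:flux}, we get
$$\P(\mathcal G)\ll(\log N)^3\,t^{-1/2}(N/t)^d\ll N^{-1/3}.$$
The Markov property at time $n_2$ now gives
$$\Psi(N)\leq C\exp(-c\log^3N)+CN^{-1/3}\Psi(\eps N/2).$$
We iterate this until the argument drops to about $\sqrt N$, which takes $\asymp\log N$ steps. The result is $\Psi(N)\ll\exp(-c\log^2N)$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
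Only the lower bound remains to be proved. After dilating $\mu$ by an integer and increasing $s$ slightly, we may assume $b_j\in\fo$. Choose $\gamma_N\in\Gamma$ with $\log|\gamma_N|_v=N\chi_v+O(1)$ for all $v\in S$, and consider the random point
$$Y:=\iota(X/\gamma_N)\in K_S/\fo.$$

\textit{Step 1: paths through $\gamma_N$.} If $Z_n=\gamma_N$, then $X/\gamma_N=P+X'$, where
$$P:=\sum_{i<n}b_{w_{i+1}}Z_i/\gamma_N\in\fo$$
and $X'$ has law $\mu$ and is independent of the first $n$ letters. Subtracting $P$ diagonally, we see that $Y$ is the class of the point with coordinate $X'$ at $v_0$ and coordinate $-P$ at each $v\in S'$.

Since $\chi_v>0$, we can fix $\eps\in(0,1/2)$ with $\E|Z_1|_v^{-\eps}<1$ for all $v\in S'$. By \eqref{eq:green},
\begin{align*}
\E\big[|P|_v^\eps\,;\ \gamma_N\text{ is visited}\big]&\ll\sum_{z\in\Gamma}G(\gamma_N/z)\,G(z)\,|z|_v^{-\eps}\\
&\ll N^{-(d-1)/2}\sum_{n\geq0}(1+n)^{(d-1)/2}\big(\E|Z_1|_v^{-\eps}\big)^n\ll N^{-(d-1)/2}.
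\end{align*}
By \eqref{eq:greenlow} and Markov's inequality, there is a compact set $\mathcal K\subset\prod_{v\in S'}K_v$ such that, for all large $N$ and all intervals $I$,
\begin{equation}\label{eq:gate}
\P(\gamma_N\text{ is visited},\ X'\in I,\ -P\in\mathcal K)\gg N^{-(d-1)/2}\mu(I).
\end{equation}

\textit{Step 2: a test function.} Let $I$ be a short interval with centre $x_I$ and $\mu(I)\geq|I|^s$. Put $H:=\log(1/|I|)$. The implied constants below do not depend on $I$, but the threshold for $N$ does.

Fix non-negative Schwartz--Bruhat functions $\phi$ on $\R$ and $\phi'$ on $\prod_{v\in S'}K_v$ with compactly supported Fourier transforms, such that $\phi\geq1$ on $[-1,1]$ and $\phi'\geq1$ on $\mathcal K$. Let $g$ be the periodisation over $\fo$ of the function $(x,x')\mapsto\phi((x-x_I)/|I|)\phi'(x')$. Then $g\geq0$, and $g(Y)\geq1$ on the event in \eqref{eq:gate}. Poisson summation gives
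$$g(Y)=\sum_{a\in\Lambda}c_a\,e(-aX/\gamma_N),\qquad|c_a|\ll|I|,$$
where $c_a=0$ unless $|a|\ll1/|I|$ and $|a|_v\ll1$ for all $v\in S'$. There are $O(1/|I|)$ such $a$, so $\sum|c_a|\ll1$. By \eqref{eq:liouville}, the non-zero ones satisfy $\log|a|_v=O(H)$ for all $v\in S$.

Put $\rho:=|I|^{-(1-s)/(2d)}$, and let $\cN$ be the event that the walk comes within distance $\rho$ of $\gamma_N$. By \eqref{eq:green} we have $\P(\cN)\ll\rho^dN^{-(d-1)/2}$. Together with \eqref{eq:gate}, this gives
\begin{equation}\label{eq:near}
\E[(g(Y)-c_0)\one_\cN]\geq N^{-(d-1)/2}\big(c|I|^s-C|I|^{(1+s)/2}\big).
\end{equation}

\textit{Step 3: paths avoiding $\gamma_N$.} Fix $a\neq0$ with $c_a\neq0$, and take $\xi=a/\gamma_N$. Then $y\in\Lambda\setminus\{0\}$, and $\log|y|_v=-N\chi_v+O(H)$ for $v\in S'$. If $\|\gamma\|\leq cN$, then $\iota(y\gamma)-y\gamma$ is close to $0$ in $K_S$, so $\theta(\gamma)=y$. Hence the last visit to the label $y$ takes place at a time $\gg N$.

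Let $\gamma$ be a site with label $y$ and $\Delta:=\|\gamma/\gamma_N\|>\rho$. The numbers $x_v:=\log|\gamma/\gamma_N|_v$, $v\in S$, have sum zero and largest modulus $\Delta$. For $v\in S'$, Lemma \ref{lem:labels}(a) gives $x_v=\log|y\gamma|_v+O(H)\leq CH$. Since $\rho$ is much larger than $H$, some $v\in S'$ has $x_v\leq-\Delta/\#S$, and then $D_v(\gamma)\gg\Delta$. As $\chi_v>0$, Proposition \ref{prop:deep} applies at this place and gives $h_\infty(\gamma)\ll_A\Delta^{-A-d}$. By Lemma \ref{lem:reduction} and \eqref{eq:lastexit},
$$|\E[e(-aX/\gamma_N)\one_{\cN^c}]|\ll_AN^{-(d-1)/2}\rho^{-A}.$$
Take $A=2d/(1-s)$, so that $\rho^{-A}=|I|$. Summing over $a\neq0$ and adding \eqref{eq:near}, we obtain
$$\Big|\sum_{a\neq0}c_a\widehat\mu(a/\gamma_N)\Big|=|\E g(Y)-c_0|\geq N^{-(d-1)/2}\big(c|I|^s-C|I|^{(1+s)/2}-C|I|\big).$$
Fix $I$ so short that the bracket is positive. Then for every large $N$, some $a$ in a fixed finite subset of $\Lambda\setminus\{0\}$ satisfies $|\widehat\mu(a/\gamma_N)|\gg N^{-(d-1)/2}$. Since $\log|a/\gamma_N|\asymp N$, the claim follows.
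\end{proof}

\subsection{Real contraction ratios}

\begin{proof}[Proof of Theorem \ref{thm:baire}]
Let $k=d-2$. For $t\in(1/6,1)^k$, let $\mu_t$ be generated by $x/2$ with weight $3/5$, by $x/3+1$ with weight $1/5$, and by the $2k$ maps $t_ix$ and $x/(6t_i)$, each with weight $1/(10k)$.

Suppose that every $t_i$ has the form $2^m3^n$ with $m,n\in\Z$. Then the rank is $2$, $\chi_2=\frac7{10}\log2$ and $\chi_3=\frac3{10}\log3$. Since also $3/5>1/2$, Theorem \ref{thm:sharp}(i) applies. Such $t$ are dense, and $\widehat\mu_t(\xi)$ is continuous in $t$. Therefore, for each $n\geq1$, the set
$$\{t:\omega(\xi)(\log\xi)^{1/2}|\widehat\mu_t(\xi)|>n\text{ for some }\xi>n\}$$
is open and dense. By Baire's theorem, the intersection of these sets contains a $t$ for which $2,3,t_1,\dots,t_k$ are multiplicatively independent. For this $t$ the rank is $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
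We begin with a local form of the average decay of \cite{Strichartz}. If the points $x_1,\dots,x_Q$ are $c$-separated and lie in an interval of length $O(Q)$, then
\begin{equation}\label{eq:sieve}
\sum_{k=1}^Q|\widehat\mu(x_k)|^2\ll Q^{1-\alpha}.
\end{equation}
Indeed, $|\widehat\mu(x)|^2\ll\int_x^{x+1}(|\widehat\mu|^2+|\widehat\mu'|^2)$, so it suffices to bound the integral of $|\widehat\mu|^2+|\widehat\mu'|^2$ over an interval of length $O(Q)$. Majorise the indicator of this interval by a non-negative function of integral $O(Q)$ whose Fourier transform is supported in $[-1/Q,1/Q]$. The integral is then $\ll Q\,(\mu\times\mu)\{|x-x'|\leq1/Q\}\ll Q^{1-\alpha}$.

Now let $N:=\log|\xi|$ be large, and put $\kappa:=\min\{1/5,1/(2l)\}$ and $Q:=\lfloor N^\kappa\rfloor$. By Dirichlet's theorem and the hypothesis, there is $\lambda=r_i^qr_j^{-m}$ with $1\leq q\leq Q$ such that $\eps:=|\log\lambda|$ satisfies
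$$e^{-\sqrt N}\ll\eps\ll1/Q.$$
Note that $\|\lambda\|\ll Q$. Choose an integer $t\asymp N$ such that $|\xi Z_t|\geq e^{N/2}$ always holds. Let $\tau>t$ be the first time with $|\xi Z_\tau|\leq1/\eps$.

By self-similarity, $|\widehat\mu(xZ_n)|$ is a submartingale for every $x\in\R$. We apply this up to time $t$, then use \eqref{eq:tv}, and then apply it from time $t$ to time $\tau$. This gives
$$|\widehat\mu(\xi)|\leq\frac1Q\sum_{k=1}^Q\E|\widehat\mu(\xi\lambda^kZ_t)|+O\Big(\frac{Q^2}{\sqrt N}\Big)\leq\E\,\frac1Q\sum_{k=1}^Q|\widehat\mu(\xi\lambda^kZ_\tau)|+O\Big(\frac{Q^2}{\sqrt N}\Big).$$
Since $|\xi Z_\tau|\asymp1/\eps$ and $Q\eps\ll1$, the points $\xi\lambda^kZ_\tau$ are monotone in $k$ with consecutive gaps $\asymp1$. By \eqref{eq:sieve} and Cauchy--Schwarz,
$$|\widehat\mu(\xi)|\ll Q^{-\alpha/2}+N^{-1/10}\ll N^{-\kappa\alpha/2}.\qedhere$$
\end{proof}

\section{Proofs of the escape estimates}\label{sec:escape}

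We first verify the basic properties of the labels. We then show that the sites from which the walk can quickly reach a deep site with a new label form small, well separated clusters. The walk rarely hits these clusters, and this gives Proposition \ref{prop:late}. The saving there is modest, but it is summable over dyadic scales, which is what the induction for Proposition \ref{prop:flux} needs.

\subsection{Properties of the labels}

\begin{proof}[Proof of Lemma \ref{lem:labels}]
Part (a) holds because $\Omega$ is bounded and contains a neighbourhood of $0$. For (b), note that
$$(\theta(\gamma)-\theta(\gamma'))\gamma=\frac\gamma{\gamma'}\big(\iota(y\gamma')-\theta(\gamma')\gamma'\big)-\big(\iota(y\gamma)-\theta(\gamma)\gamma\big)\in\frac\gamma{\gamma'}\Omega-\Omega.$$
This gives the upper bounds, and \eqref{eq:liouville} gives the lower bounds.

For (c), call a site $\gamma$ \textit{bad} if $\iota(y\gamma)\notin\Lambda+U$. If $\gamma$ is not bad, then $\iota(y\gamma)-\theta(\gamma)\gamma\in U$. Multiplying by $r_j$ shows that $\theta(\gamma r_j)=\theta(\gamma)$ for every $j$. Thus each change is a step from a bad site.

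If $\gamma$ is bad, then \eqref{eq:dual} provides $\beta\in B$ with $\dist((b_1-b_2)\xi\gamma\gamma_0\beta,\Z)>\delta$. The trajectory goes from $\gamma$ to $\gamma\gamma_0\beta$ in a bounded number of steps with probability $\gg1$. By \eqref{eq:kill}, there is therefore a constant $\ell$ such that a walk at a bad site is killed within $\ell$ steps with probability at least $c$. Apply the strong Markov property at successive visits to bad sites that are at least $\ell$ steps apart. A walk alive at its $k$th change has survived at least $k/\ell-1$ such trials.
\end{proof}

\subsection{Separation of the exits}
For a label $\theta$ and $s,L\geq1$, let $E(\theta,s,L)$ be the set of sites $\gamma$ with $\theta(\gamma)=\theta$ for which there is a site $\gamma'$ satisfying
$$\|\gamma'/\gamma\|\leq s,\qquad\theta(\gamma')\neq\theta,\qquad D(\gamma')\geq L.$$

\begin{lemma}\label{lem:separation}
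There is $c_0\in(0,1)$ such that the following hold whenever $1\leq s\leq c_0L$.
\begin{enumerate}[\upshape(i)]
\item Two sites of $E(\theta,s,L)$ at distance at most $2c_0L$ are at distance $O(s)$.
\item Every $\gamma\in E(\theta,s,L)$ satisfies $\log|\theta\gamma|_v=O(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\gamma_1,\gamma_2$ be the two sites, with corresponding sites $\gamma_1',\gamma_2'$. The latter have depth at least $L$ and are at distance at most $4c_0L$. If $c_0$ is small, \eqref{eq:different} forces them to have the same label $\theta'$. By Lemma \ref{lem:labels}(b), $\log|(\theta-\theta')\gamma_i|_u=O(s)$ for $i=1,2$ and all $u\in S$. Subtracting gives $\|\gamma_1/\gamma_2\|\ll s$.

(ii) With $\theta'=\theta(\gamma')$ we have $|\theta'\gamma|_v\leq e^{s-L}$, whereas $|(\theta-\theta')\gamma|_v\geq e^{-Cs}$. If $c_0$ is small, it follows that $|\theta\gamma|_v\gg e^{-Cs}$. The upper bound is Lemma \ref{lem:labels}(a).
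\end{proof}

The next lemma concerns only the trajectory, and ignores the killing.

\begin{lemma}\label{lem:hitting}
For $s\geq1$, $R\geq1/c_0$ and an integer $t\geq1$,
$$\P_\gamma\big(Z_n\in E(\theta,s,Rs)\text{ for some }n\geq t\big)\ll\frac1R+\frac{Rs}{\sqrt t}.$$
\end{lemma}

\begin{proof}
Write $E=E(\theta,s,Rs)$, and let $E^+$ be its $\sigma s$-neighbourhood. Let $V$ be uniform in the ball of radius $Rs$ around $1$ and independent of the walk. By \eqref{eq:tv}, replacing $(Z_n)_{n\geq t}$ by $(Z_nV)_{n\geq t}$ changes the probability by $O(Rs/\sqrt t)$.

By Lemma \ref{lem:separation}(i), a ball of radius $Rs$ contains $O(s^d)$ sites of $E^+$. Hence, given the walk, the probability that $Z_nV\in E^+$ is $O(R^{-d})$. By Lemma \ref{lem:separation}(ii), this probability is zero unless $\log|\theta Z_n|_v=O(Rs)$. The real random walk $\log|Z_n|_v$ has bounded steps and positive drift, so the expected number of such $n$ is $O(Rs)$. The expected number of visits of $Z_nV$ to $E^+$ is thus $O(sR^{1-d})$.

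A visit to $E$ forces at least $s$ visits to $E^+$. So $Z_nV$ visits $E$ with probability $O(R^{1-d})$, which is $O(1/R)$ because $d\geq2$.
\end{proof}

\subsection{Passing from a long run to a deep site}
Call a trajectory \textit{$(t,n)$-regular} if $\log|Z_j/Z_i|_v\geq\chi(j-i)/2$ whenever $0\leq i<j\leq n$ and $j-i\geq t$. By Hoeffding's inequality, this fails with probability $O(n^2e^{-ct})$. On such a trajectory, \eqref{eq:same} shows that
\begin{equation}\label{eq:run}
\text{a run in $[0,n]$ of length $\ell\geq t$ starts at a site of depth at least $\chi\ell/2-C$.}
\end{equation}

For an integer $t$, let $\cT_t$ be the event that there are times $m$ and $n$ with $m+t<n\leq t^2$ such that $[m,m+t]$ is a run, the walk is alive at time $n$, $\theta(Z_n)\neq\theta(Z_m)$ and $D(Z_n)\geq t$.

\begin{lemma}\label{lem:transition}
We have $\P_\gamma(\cT_t)\ll\exp(-c\sqrt{\log t})$.
\end{lemma}

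\begin{proof}
We may assume that $t$ is large. Put $k:=\lfloor\sqrt{\log t}\rfloor$, $R:=\lceil e^{k/10}\rceil$ and $s_i:=R^{i+1}$, so that $s_{k+1}\leq t^{1/4}$. At a cost of $O(e^{-ck})$, we may assume that the trajectory is $(R,t^2)$-regular and makes fewer than $k$ changes up to time $n$. Extending the run backwards, we may also assume that $m$ is $0$ or the time of a change. Thus $m$ is one of $k$ stopping times.

Let $\theta:=\theta(Z_m)$, and let $\tau\geq m+t$ be the last time before $n$ with label $\theta$. We claim that
\begin{equation}\label{eq:claim}
Z_\tau\in E(\theta,\sigma s_i,\chi s_{i+1}/4)\qquad\text{for some }0\leq i\leq k.
\end{equation}
If $n\leq\tau+s_k$, this holds with $i=k$ and $\gamma'=Z_n$. Otherwise one of the $k$ intervals $[\tau+s_i,\tau+s_{i+1}]$, $0\leq i<k$, is a run. Its label differs from $\theta$ by the choice of $\tau$, and by \eqref{eq:run} its first site has depth at least $\chi s_{i+1}/4$. This proves \eqref{eq:claim}.

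For each of the $k$ stopping times and each $i$, apply Lemma \ref{lem:hitting} to the walk restarted at that time. The total probability of \eqref{eq:claim} is $O(k^2(R^{-1}+t^{-1/4}))$, which is $O(e^{-ck})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:late}]
Let $L$ be large in terms of $\eps$, and put $t:=\lfloor L^{2/3}\rfloor$, so that $ML\leq t^2$. Suppose that $\cL(L,\eps)$ occurs with the time $n$. At a cost of $O(L^{-1})$, we may assume that the trajectory is $(t,ML)$-regular and makes fewer than $\log^2L$ changes up to time $n$. We show that $\cT_t$ then occurs, which is enough by Lemma \ref{lem:transition}.

The interval $[1,\eps L/2]$ contains a run $[m,m+t]$. Let $\theta$ be its label, and note that $D(Z_m)<L$. If $j\in[\eps L,n]$ and $\theta(Z_j)=\theta$, then \eqref{eq:same} gives
$$-C\leq D(Z_j)<L-\chi(j-m)/2.$$
Hence $D(Z_j)<L$ and, by the choice of $M$, $j<ML/4$.

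If $D(Z_n)\geq L$, it follows that $\theta(Z_n)\neq\theta$, so $\cT_t$ occurs. Otherwise $n\geq ML/2$, and $[ML/4,ML/2]$ contains a run of length at least $L^{3/4}$. Its first site has a label different from $\theta$, and has depth at least $t$ by \eqref{eq:run}. Again $\cT_t$ occurs.
\end{proof}

\subsection{Summing the escape probabilities}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
For $L$ a power of $2$, let $\Phi(L)$ be the supremum of
$$\sum_{\gamma\in\mathcal B,\ \theta(\gamma)=\theta}h_L(\gamma)$$
over all frequencies, all labels $\theta$ and all balls $\mathcal B$ of radius $c_0L$. Trivially $\Phi(L)\ll L^d$. We shall show that $\Phi$ is bounded. The first assertion then follows by monotonicity and a covering argument, and the second follows on letting $L\to\infty$.

Let $\eps>0$ be a small constant and let $L$ be large. Fix a label $\theta$ and a ball $\mathcal B$ of radius $2c_0L$. We split the paths counted by $h_{2L}(\gamma)$, where $\gamma\in\mathcal B$ and $\theta(\gamma)=\theta$, into two classes.

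\textit{Paths with $T_{2L}\leq\eps L$.} Such a path reaches depth $2L$ with a new label within $\eps L$ steps. It therefore starts in $\mathcal B\cap E(\theta,\sigma\eps L,2L)$. By Lemma \ref{lem:separation}(i), this set has diameter $O(\eps L)$. We fix $\eps$ so small that the set lies in a single ball of radius $c_0L$. Since $h_{2L}\leq h_L$, these paths contribute at most $\Phi(L)$, with no constant lost.

\textit{Paths with $T_{2L}>\eps L$.} Let $L'$ be the largest power of $2$ with $ML'\leq\eps L/2$. Then $L'\asymp L$ and $T_{L'}\leq\eps L/2$. Up to time $T_{L'}$, the path is one of those counted by $h_{L'}(\gamma)$. Restarted at $T_{L'}$, it realises $\cL(2L,\eps/4)$ with $n=T_{2L}-T_{L'}$. The ball $\mathcal B$ is covered by $O(1)$ balls of radius $c_0L'$. By the strong Markov property and Proposition \ref{prop:late}, these paths contribute $O(\exp(-c\sqrt{\log L})\,\Phi(L'))$.

Writing $\Phi_k:=\max_{j\leq k}\Phi(2^j)$, we have shown that
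$$\Phi_{k+1}\leq\big(1+Ce^{-c\sqrt k}\big)\Phi_k$$
for all large $k$. Since $\sum_ke^{-c\sqrt k}<\infty$, the sequence $\Phi_k$ is bounded.
\end{proof}

\subsection{Escape from a deep site}

\begin{proof}[Proof of Proposition \ref{prop:deep}]
We may assume that $\rho$ is large. Consider a path counted by $h_\infty(\gamma)$. It never returns to the label $\theta(\gamma)$, so \eqref{eq:different} provides an integer constant $C_1$ such that
$$D(Z_j)\leq C_1j\qquad\text{for }1\leq j<\rho/C_1.$$
Let $\sqrt\rho\leq n\leq\rho/(4C_1)$ and put $L:=4C_1n$. Then $D(Z_j)<L$ for $n<j\leq3n$. Hence the walk restarted at time $n$ has $T_L>2n$, and it realises $\cL(L,1/(2C_1))$.

This event is decided by time $M_1n$, where $M_1:=1+4C_1M$. By Proposition \ref{prop:late}, its conditional probability given the past up to time $n$ is $O(\exp(-c\sqrt{\log\rho}))$. Let $n$ run through the powers of $M_1$ in the range above. There are $\gg\log\rho$ of them, and the intervals $[n,M_1n]$ do not overlap. The Markov property gives
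$$h_\infty(\gamma)\ll\exp\big(-c(\log\rho)^{3/2}\big),$$
which implies the claim.
\end{proof}

\end{document}
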